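# An Optimal Simulation of Hidden Subgroup Oracles by Coset States

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the relation between two access models for the hidden subgroup problem (HSP). In the *oracle* model, an algorithm makes arbitrary adaptive quantum queries to a function that hides the subgroup. In the *coset sampling* model, also called the standard method, it only receives random coset states. One query produces one coset state, but to our knowledge no general simulation in the other direction was known. In particular, Regev's reduction from lattice problems [SIAM J. Comput. 2004] is stated only for dihedral HSP algorithms that work by coset sampling.

We prove that the standard method loses no generality. For every finite group, an algorithm making $T$ queries can be simulated to constant error from $O(T)$ coset states, with polynomial overhead in time. This bound holds when the values of the hiding function have $\Omega(\log T)$ bits, with a large enough implied constant, and it is optimal up to a constant factor. For shorter values, $\mathrm{poly}(T)$ states suffice. Consequently, the dihedral HSP and the dihedral coset problem are polynomial-time equivalent, the coset sampling assumption can be dropped from Regev's reduction, and the state hidden subgroup problem reduces to the ordinary HSP over the same group.

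## 1 Introduction

The hidden subgroup problem is a common framework for many quantum algorithms with superpolynomial speedups. Let $G$ be a finite group. A function $f:G\to\{0,1\}^\ell$ *hides* a subgroup $H\le G$ if $f(x)=f(x')$ holds exactly when $xH=x'H$. We call its values *labels*. Given the oracle
$$O_f|x,v\rangle=|x,v\oplus f(x)\rangle,$$
the task is to find generators of $H$. Abelian groups admit efficient algorithms, and polynomially many queries suffice for every group [EHK04]. For the dihedral group of order $2N$, Kuperberg [Kup05] gave an algorithm running in time $2^{O(\sqrt{\log N})}$.

These algorithms follow the *standard method*. They query $f$ on the uniform superposition over $G$ and discard the label, which leaves the *coset state*
$$\rho_H=\frac1{|G|}\sum_{g\in G}|gH\rangle\langle gH|,\qquad |gH\rangle=\frac1{\sqrt{|H|}}\sum_{h\in H}|gh\rangle .$$
Much of the evidence for the hardness of the nonabelian HSP concerns this method. Regev [Reg04] showed that an efficient dihedral HSP algorithm *that samples cosets* yields an efficient quantum algorithm for the $\mathrm{poly}(n)$-unique shortest vector problem (unique-SVP). His reduction goes through the *dihedral coset problem* (DCP), which asks for $d\in\mathbb Z_N$ given states $(|0,x\rangle+|1,x+d\rangle)/\sqrt2$ with arbitrary unknown $x$. The results of Bacon, Childs and van Dam [BCvD06] and of Chia and Hallgren [CH16] are also about coset states. Both papers point out that the known algorithms all begin by preparing them.

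An oracle algorithm has many other options. It can query nonuniform states, choose queries adaptively, compute with the labels, and erase a label with a later query. This raises the following question: *can these options make the HSP easier than it is with coset states alone?*

We fix some conventions before answering it. Group elements have unique encodings of length $\mathrm{poly}(\log|G|)$. Multiplication, inversion and preparation of the uniform superposition over $G$ take polynomial time. Logarithms are to base 2. A problem is specified by a family $\mathcal H$ of subgroups and a label length $\ell\le\mathrm{poly}(\log|G|)$ with $2^\ell\ge[G:H]$ for all $H\in\mathcal H$. An oracle algorithm must succeed with probability at least $2/3$ on every function that hides a member of $\mathcal H$. Let $Q_\ell(\mathcal H)$ be the least number of queries needed to identify $H\in\mathcal H$, and let $S(\mathcal H)$ be the least number of copies of $\rho_H$ needed for the same task.

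We show that the two models have the same power.

**Theorem 1.1.** *The following statements hold.*

1. *For every family of finite groups and subgroups, the HSP has a polynomial-time quantum algorithm if and only if it has one that uses only copies of $\rho_H$.*
2. *For every $G$, $\mathcal H$ and $\ell\ge2\log|G|+4$, we have $Q_\ell(\mathcal H)\le S(\mathcal H)\le O(Q_\ell(\mathcal H))$, with an absolute implied constant.*

The theorem follows from a simulation that applies to any oracle algorithm, whatever task it performs. Circuits may use arbitrary one- and two-qubit gates. Approximating them over a fixed universal gate set costs the usual polylogarithmic factor in time.

**Theorem 1.2.** *There is an absolute constant $C$ for which the following holds. Let $\mathcal A$ make $T\ge1$ quantum queries to a function $G\to\{0,1\}^\ell$, and let $0<\varepsilon<1/2$. There is an algorithm $\mathcal B$ that makes no queries and receives $m$ copies of $\rho_H$. For every $H$ of index at most $2^\ell$, its output is within trace distance $\varepsilon$ of the output of $\mathcal A$ on a uniformly random function hiding $H$. Moreover:*

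1. *If $2^\ell\ge\min\{|G|^2,CT^3\}/\varepsilon$, then*
$$m=O\left(T+\frac{T\log(1/\varepsilon)}{\log(T+1)}\right).$$
2. *For every $\ell$, we have $m=\mathrm{poly}(T,1/\varepsilon)$.*

*The algorithm $\mathcal B$ runs $\mathcal A$ once, and uses $O(m^2)$ additional group operations and $\mathrm{poly}(m,\ell,\log|G|)$ other gates.*

In item 1, $O(T)$ copies suffice even for error $1/\mathrm{poly}(T)$. The linear dependence on $T$ cannot be improved, since the dihedral HSP can be solved with $O(\log N)$ queries [EH00] and needs $\Omega(\log N)$ coset states [BCvD06]. The simulation uses no Fourier transform over $G$.

*Proof of Theorem 1.1.* One query prepares one copy of $\rho_H$, which gives one direction of each item.

For item 1, run the oracle algorithm twice and keep the output elements $g$ for which $f(g)=f(e)$, where $e$ is the identity. They generate $H$ with probability at least $8/9$. Now apply Theorem 1.2 with $\varepsilon=1/16$.

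For item 2, take the majority of the subgroups returned by three runs of an optimal algorithm. It is correct with probability at least $20/27$. As $2^\ell\ge16|G|^2$, item 1 of Theorem 1.2 applies with $\varepsilon=1/16$. The resulting algorithm succeeds with probability at least $20/27-1/16>2/3$. ∎

For the dihedral group we obtain the following equivalence.

**Corollary 1.3.** *The dihedral HSP is solvable in quantum polynomial time if and only if the DCP is. Any polynomial-time algorithm for the dihedral HSP yields a quantum polynomial-time algorithm for $\mathrm{poly}(n)$-unique-SVP. If it makes $O(\log^cN)$ queries, for a constant $c>0$, on labels of length at least $2\log(2N)+4$, then it yields one for $\Theta(n^{1/2+2c})$-unique-SVP.*

Section 4 proves this corollary and gives the reduction from the state hidden subgroup problem. All our results concern algorithms that treat $f$ as a black box. They do not restrict algorithms that exploit the structure of a particular hiding function.

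### 1.1 Previous ideas and our techniques

A classical simulator would sample labels lazily, keeping a table of the cosets queried so far. Zhandry's compressed oracle [Zha19] is the quantum version of such a table. It answers a query by locating or creating the relevant entry, updating it, and deleting it if its value has become zero. We use this description of a random function and this pattern of updates.

The difficulty is that the keys of our table are cosets of an unknown subgroup. We cannot store a representative $x$ in place of $xH$. Doing so would record which representative was queried, and would destroy the interference that HSP algorithms rely on. We need keys that depend only on the coset and that can be created, compared and erased coherently.

Translating a coset state on the right provides such a key. If $|\Phi\rangle$ purifies $\rho_H$ and $R_x|g\rangle=|gx^{-1}\rangle$, then the vectors $R_x|\Phi\rangle$ are equal within a coset and orthogonal across cosets. They serve as quantum fingerprints of the cosets, in the spirit of [BCWW01]. To compare a stored key with a query $x$, we would like to apply $R_x^\dagger$ and check whether the result is $|\Phi\rangle$. However, we do not know $|\Phi\rangle$, and we do not hold its purifying half.

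We therefore place each key on a set of $k$ copies, and keep *the choice of this set in uniform superposition*. Suppose we apply $R_x^\dagger$ to the chosen copies. If the key was $xH$, they return to $|\Phi\rangle$ and look like unused copies, so the different choices of the set interfere perfectly. If the key was another coset, they are orthogonal to $|\Phi\rangle$ and reveal which set was chosen. Testing whether the choice is in uniform superposition thus compares the two cosets, with error equal to the reciprocal of the number of choices. A pool of $2kT$ copies leaves at least $(T+1)^k$ choices for each of $T$ keys, so a constant $k$ suffices.

Repeated tests that barely disturb a common supply of coset states go back to Ettinger, Høyer and Knill [EHK04]. Superpositions over subsets of registers appear in the measurements studied in [Reg04, BCvD06, MR05]. Here the subsets serve as the erasable memory of an oracle.

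### 1.2 Other related work

Koiran, Nesme and Portier [KNP07] proved query lower bounds for the abelian HSP by the polynomial method. Hallgren, Moore, Rötteler, Russell and Sen [HMRRS10] showed that coset-state approaches to graph isomorphism need joint measurements on many registers. Brakerski, Kirshanova, Stehlé and Wen [BKSW18] proved that learning with errors is equivalent to an extrapolated form of the DCP.

Bouland, Giurgică-Tiron and Wright [BGW25] introduced the state hidden subgroup problem. Liu, Carrasco, Eisert and Bellante [LCEB26] determined its sample and query complexity for abelian groups. Tomer and Zhandry [TZ25] gave a compressed oracle that uses copies of an advice state. In their setting the state determines the distribution of the oracle's values. In ours it determines which inputs must receive the same value.

## 2 A Simulation of Random Labelings

In this section we solve a simulation problem that does not involve groups. Let $X$ be a finite set, and let $(U_x)_{x\in X}$ be unitaries acting on a common register. A *call* applies $U_x$ or $U_x^\dagger$, controlled on a register holding $x$ and on one further bit.

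**Definition 2.1 (Encoding an equivalence relation).** A state $\rho$ *encodes* an equivalence relation $\sim$ on $X$ if
$$\operatorname{tr}(\rho\,U_x^\dagger U_{x'})=\begin{cases}1,&x\sim x',\\0,&x\not\sim x'.\end{cases}$$

Write $Y$ for the set of classes and $[x]$ for the class of $x$. A *random labeling* is a function $x\mapsto F([x])$, where $F:Y\to\{0,1\}^\ell$ is uniformly random.

**Theorem 2.2.** *Let $k,T\ge1$, and let $\mathcal A$ make $T$ quantum queries to a function $X\to\{0,1\}^\ell$. There is an algorithm that receives $2kT$ copies of a state $\rho$, runs $\mathcal A$ once, and uses $4kT^2$ calls and $\mathrm{poly}(k,T,\ell)$ other gates. Whenever $\rho$ encodes an equivalence relation, its output is within trace distance*
$$4T^2(T+1)^{-k/2}$$
*of the output of $\mathcal A$ on a random labeling. The algorithm does not depend on $\rho$ or on the relation.*

### 2.1 Basic tools and notions

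**Keys.** Fix a purification $\Phi$ of $\rho$, and let $U_x$ act as the identity on the purifying register. That register is used only in the analysis. By Definition 2.1, the unit vectors $U_x\Phi$ and $U_{x'}\Phi$ are equal if $x\sim x'$ and orthogonal otherwise. Hence
$$\phi_{[x]}:=U_x\Phi$$
defines an orthonormal family $(\phi_y)_{y\in Y}$, and
$$U_x^\dagger\phi_{[x]}=\Phi,\qquad U_x^\dagger\phi_z\perp\Phi\quad\text{for }z\ne[x].\tag{1}$$

**Databases.** We recall the Fourier description of a random oracle from [Zha19]. Let $V=\mathbb F_2^\ell$. By deferring measurements and conjugating the answer register with Hadamard gates, we may assume that $\mathcal A$ is unitary and that each query has the form
$$|x,\tau\rangle\mapsto(-1)^{\tau\cdot F([x])}|x,\tau\rangle .$$
A *database* is a function $D:Y\to V$, with support $\operatorname{supp}D=\{y:D(y)\ne0\}$. The vectors
$$|D\rangle=|V|^{-|Y|/2}\sum_{F:Y\to V}(-1)^{\sum_yD(y)\cdot F(y)}|F\rangle$$
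are orthonormal. Choosing $F$ at random is equivalent to starting an auxiliary register in $|D=0\rangle$ and tracing it out at the end. A query then acts as
$$\mathsf O|x,\tau\rangle|D\rangle=|x,\tau\rangle|D+\tau\delta_{[x]}\rangle,\tag{2}$$
where $\delta_y$ is the indicator function of $y$. After $t$ queries, only databases with $|\operatorname{supp}D|\le t$ occur.

**Slots and assignments.** Put $m=2kT$. We keep the $m$ copies of $\rho$ in registers called *slots*, and regard each slot as being in the state $\Phi$. An *assignment* is a tuple $J=(J_1,\dots,J_T)$ of pairwise disjoint $k$-element subsets of $\{1,\dots,m\}$. Let $\mathcal J$ be the set of assignments. For unit vectors $\chi_1,\dots,\chi_T$, define a state of an assignment register and the slots by
$$\Gamma(\chi_1,\dots,\chi_T)=\frac1{\sqrt{|\mathcal J|}}\sum_{J\in\mathcal J}|J\rangle\otimes\bigotimes_{s=1}^m\xi_{J,s},\qquad
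\xi_{J,s}=\begin{cases}\chi_i,&s\in J_i,\\ \Phi,&s\notin\bigcup_iJ_i.\end{cases}$$

Fix $i$, and partition $\mathcal J$ into *blocks* according to the sets $(J_j)_{j\ne i}$. Every block has size
$$K=\binom{m-k(T-1)}{k}=\binom{k(T+1)}{k}\ge(T+1)^k.\tag{3}$$
Let $P_i$ be the orthogonal projector onto the span of the uniform superpositions over these blocks. It acts only on the assignment register.

For $B\subseteq\{1,\dots,T\}$, let $\mathcal L_B$ be the span of the states $\Gamma(\chi_1,\dots,\chi_T)$ with $\chi_j\perp\Phi$ for $j\in B$ and $\chi_j=\Phi$ for $j\notin B$. In the $J$-component of such a state, the slots in $\bigcup_{j\in B}J_j$ are orthogonal to $\Phi$, and all other slots equal $\Phi$. The spaces $\mathcal L_B$ are therefore mutually orthogonal. Put $\mathcal L=\bigoplus_B\mathcal L_B$, and let $\Pi_i$ be the projector onto $\bigoplus_{B\not\ni i}\mathcal L_B$.

The projector $\Pi_i$ checks whether $\chi_i=\Phi$, and it depends on the unknown state. The next lemma allows us to use $P_i$ in its place.

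**Lemma 2.3.** *For every $v\in\mathcal L$ and every $i$,*
$$\|(P_i-\Pi_i)v\|\le K^{-1/2}\|v\|.$$

*Proof.* Write $v=v_0+v_1$ with $v_0=\Pi_iv$. If $\chi_i=\Phi$, then the slot vector in the definition of $\Gamma$ is the same for all $J$ in a block. Thus $P_iv_0=v_0$, and $(P_i-\Pi_i)v=P_iv_1$.

Expand $v_1=\sum_J|J\rangle\otimes u_J$. Since $v_1\in\bigoplus_{B\ni i}\mathcal L_B$, the vector $u_J$ lies in the subspace where every slot of $J_i$ is in $\Phi^\perp$ and every slot outside $\bigcup_jJ_j$ is in the state $\Phi$.

Let $J\ne J'$ belong to the same block, and pick $s\in J_i\setminus J_i'$. Then $s$ belongs to none of the sets of $J'$. Slot $s$ is in $\Phi^\perp$ in $u_J$ and is in the state $\Phi$ in $u_{J'}$, so $u_J\perp u_{J'}$. Summing over the blocks $\beta$ gives
$$\|P_iv_1\|^2=\frac1K\sum_\beta\Big\|\sum_{J\in\beta}u_J\Big\|^2=\frac1K\sum_J\|u_J\|^2=\frac{\|v_1\|^2}{K}\le\frac{\|v\|^2}{K}.\qquad∎$$

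This is an operator norm bound on $\mathcal L$, so it remains true when $v$ is entangled with other registers.

### 2.2 Proof of Theorem 2.2

**The simulator.** Besides the slots and the assignment register, the simulator holds *values* $w=(w_1,\dots,w_T)\in V^T$ and a *pointer* in $\mathbb Z_{T+1}=\{0,1,\dots,T\}$. We call the indices $1,\dots,T$ *cells*. Cell $i$ has value $w_i$ and owns the slots in $J_i$. Initially the values and the pointer are zero, and the assignment register is in uniform superposition.

Controlled on the query point $x$, the unitary $\mathsf{Open}$ performs three steps.

1. Apply $U_x^\dagger$ to every slot in $\bigcup_{i:w_i\ne0}J_i$.
2. For $i=1,\dots,T$, controlled on $w_i\ne0$, apply
$$P_i\otimes\mathsf{Inc}^i+(I-P_i)\otimes I,$$
where $\mathsf{Inc}$ adds 1 to the pointer modulo $T+1$.
3. Let $Z=\{i:w_i=0\}$. If $Z\neq\emptyset$, apply to the pointer the unitary that exchanges $|0\rangle$ with $|Z|^{-1/2}\sum_{i\in Z}|i\rangle$ and fixes their orthogonal complement.

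The unitary $\mathsf{Add}$ adds $\tau$ to $w_i$ if the pointer equals $i\ne0$, and does nothing if the pointer is zero. Each query $|x,\tau\rangle$ is answered by
$$\mathsf{Sim}=\mathsf{Open}^\dagger\cdot\mathsf{Add}\cdot\mathsf{Open}.$$

**Encoding a database.** Suppose $\operatorname{supp}D\subseteq\Sigma\subseteq Y$, and let $c$ be an injection from $\Sigma$ to the cells. Define
$$|D,c\rangle=|w\rangle\otimes\Gamma(\chi_1,\dots,\chi_T),$$
where $w_{c(z)}=D(z)$ and $\chi_{c(z)}=\phi_z$ for $z\in\Sigma$, while $w_i=0$ and $\chi_i=\Phi$ for the remaining cells. Define $|D,c\rangle_x$ in the same way, but with $\chi_{c(z)}=U_x^\dagger\phi_z$ for $z\in\Sigma$.

Write $(T)_t=T!/(T-t)!$. If $t=|\operatorname{supp}D|\le T$, the *closed encoding* of $D$ is
$$|\mathrm{cl}(D)\rangle=\frac1{\sqrt{(T)_t}}\sum_c|D,c\rangle|0\rangle,$$
where $c$ ranges over the injections with domain $\operatorname{supp}D$, and the last register is the pointer. The initial state of the simulator is $|\mathrm{cl}(0)\rangle$.

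**Claim 2.4.** *The map $E:|D\rangle\mapsto|\mathrm{cl}(D)\rangle$ is an isometry on the span of the databases with $|\operatorname{supp}D|\le T$.*

*Proof.* It suffices to show that the unit vectors $|D,c\rangle$, where $c$ has domain $\operatorname{supp}D$, are pairwise orthogonal. Consider two distinct pairs $(D,c)$ and $(D',c')$. If their value vectors differ, the states are orthogonal.

Otherwise $c$ and $c'$ have the same image, namely the cells of nonzero value. Since the pairs are distinct, some cell $i$ satisfies $i=c(z)=c'(z')$ with $z\ne z'$. For every assignment $J$, the slots in $J_i$ hold $\phi_z$ in one state and $\phi_{z'}$ in the other. The states are again orthogonal. ∎

Call $(x,D)$ *admissible* if $\Sigma=\operatorname{supp}D\cup\{[x]\}$ has at most $T$ elements. In that case the *open encoding* is
$$|\mathrm{op}_x(D)\rangle=\frac1{\sqrt{(T)_{|\Sigma|}}}\sum_c|D,c\rangle_x\,|c([x])\rangle,$$
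where $c$ ranges over the injections with domain $\Sigma$. Changing $D$ at $[x]$ changes neither $\Sigma$ nor the slot vectors. It therefore preserves admissibility, and
$$\mathsf{Add}\,|x,\tau\rangle|\mathrm{op}_x(D)\rangle=|x,\tau\rangle|\mathrm{op}_x(D+\tau\delta_{[x]})\rangle.\tag{4}$$

**Analyzing one query.** Let $\mathsf{Ideal}$ be the unitary obtained from $\mathsf{Open}$ by replacing each $P_i$ with $\Pi_i$.

**Lemma 2.5.** *For every admissible $(x,D)$,*
$$\mathsf{Ideal}\,|x\rangle|\mathrm{cl}(D)\rangle=|x\rangle|\mathrm{op}_x(D)\rangle.$$

*Proof.* Put $y=[x]$ and $t=|\operatorname{supp}D|$. Step 1 maps each term $|D,c\rangle|0\rangle$ to $|D,c\rangle_x|0\rangle$. By (1), the assignment and slot registers of this term lie in $\mathcal L_B$ for $B=c(\operatorname{supp}D\setminus\{y\})$. The ideal Step 2 therefore adds $i$ to the pointer exactly when $w_i\ne0$ and $i\notin B$.

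Suppose first that $y\in\operatorname{supp}D$. The only such cell is $c(y)$, so the pointer becomes $c(y)$. This index is nonzero and lies outside $Z$, so Step 3 fixes it. Summing over $c$ gives $|\mathrm{op}_x(D)\rangle$.

Now suppose that $y\notin\operatorname{supp}D$. There is no such cell, and the pointer stays zero. Admissibility gives $|Z|=T-t\ge1$, so Step 3 produces
$$\frac1{\sqrt{T-t}}\sum_{i\in Z}|D,c\rangle_x|i\rangle .$$
Let $c_i$ extend $c$ by $c_i(y)=i$. Since $D(y)=0$ and $U_x^\dagger\phi_y=\Phi$, we have $|D,c\rangle_x=|D,c_i\rangle_x$. Every injection with domain $\operatorname{supp}D\cup\{y\}$ arises from exactly one pair $(c,i)$, and $(T)_t(T-t)=(T)_{t+1}$. Summing over $c$ again gives $|\mathrm{op}_x(D)\rangle$. ∎

**Lemma 2.6.** *Let $\psi$ be a unit vector on the registers of $\mathcal A$ and the database, supported on admissible pairs $(x,D)$. Then*
$$\|\mathsf{Sim}\,E\psi-E\,\mathsf O\psi\|\le\frac{4T}{\sqrt K}.$$

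*Proof.* We first show that
$$\|(\mathsf{Open}-\mathsf{Ideal})E\psi\|\le\frac{2T}{\sqrt K}.\tag{5}$$
Let $\widehat{\mathcal L}$ be the tensor product of $\mathcal L$ with all the other registers. By Claim 2.4 and (1), Step 1 maps $E\psi$ to a unit vector in $\widehat{\mathcal L}$.

Let $M_i$ be the $i$-th operation of Step 2, and let $M_i'$ be its ideal version. On the subspace $w_i\ne0$, their difference is
$$(P_i-\Pi_i)\otimes(\mathsf{Inc}^i-I),$$
and on the subspace $w_i=0$ it vanishes. By Lemma 2.3, the restriction of $M_i-M_i'$ to $\widehat{\mathcal L}$ has norm at most $2/\sqrt K$. Each $M_i'$ preserves $\widehat{\mathcal L}$, and
$$M_T\cdots M_1-M_T'\cdots M_1'=\sum_{i=1}^TM_T\cdots M_{i+1}(M_i-M_i')M_{i-1}'\cdots M_1'.$$
Step 3 is the same unitary in both procedures, so (5) follows.

The vector $\mathsf O\psi$ is also supported on admissible pairs, so (5) applies to it as well. Lemma 2.5, together with (2) and (4), gives
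$$\mathsf{Add}\cdot\mathsf{Ideal}\,E\psi=\mathsf{Ideal}\,E\,\mathsf O\psi.$$
Applying (5) once to each side, we conclude that
$$\|\mathsf{Sim}\,E\psi-E\,\mathsf O\psi\|=\|\mathsf{Add}\cdot\mathsf{Open}\,E\psi-\mathsf{Open}\,E\,\mathsf O\psi\|\le\frac{4T}{\sqrt K}.\qquad∎$$

**Cost of the simulation.** In Step 1 we compute a control bit for each slot, make one call, and uncompute the bit. Each query thus uses $2m$ calls, for a total of $4kT^2$.

For Step 2, fix the sets $J_j$ with $j\ne i$. The lexicographic rank of $J_i$ among the $K$ available sets is computable in time $\mathrm{poly}(m)$, and so is the inverse map. We can therefore replace $J_i$ reversibly by its rank. In this representation, $P_i$ projects onto the uniform superposition over $\{0,\dots,K-1\}$, which has a preparation circuit of size $\mathrm{poly}(\log K)$. We undo this preparation, add $i$ to the pointer if the result is zero and $w_i\neq0$, and then restore the representation.

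The initial superposition over $\mathcal J$ is prepared from ranks in the same way. Step 3 is the reflection in the hyperplane orthogonal to $|0\rangle-|Z|^{-1/2}\sum_{i\in Z}|i\rangle$. Both it and $\mathsf{Add}$ have circuits of size $\mathrm{poly}(T,\ell)$. None of these operations depends on $\rho$ or acts on a purifying register.

**Putting things together.** Compare the simulation with the exact execution described by (2). Before each query of the exact execution, every database has support of size at most $T-1$, so Lemma 2.6 applies. The initial states correspond under $E$, and $E$ commutes with the operations of $\mathcal A$ between queries.

Since $\mathsf{Sim}$ is unitary, the errors of the $T$ queries add. If $\psi_T$ is the final state of the exact execution, the final state of the simulation is within Euclidean distance $4T^2/\sqrt K$ of $E\psi_T$. The isometry $E$ acts only on the database, so $E\psi_T$ and $\psi_T$ have the same reduced state on the registers of $\mathcal A$. The trace distance between pure states is at most their Euclidean distance, and a partial trace cannot increase it. The theorem now follows from (3). ∎

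## 3 A Simulation of Hidden Subgroup Oracles

We now apply Theorem 2.2 to coset states, and pass from random labelings to hiding functions. For labels of intermediate length we use the following result.

**Lemma 3.1 (Zhandry [Zha15]).** *There is an absolute constant $C_0$ such that, whenever $|Y|\le M$, an algorithm making $T$ quantum queries distinguishes a uniformly random function $Y\to\{1,\dots,M\}$ from a uniformly random injection with advantage at most $C_0T^3/M$.*

*Proof of Theorem 1.2.* Set $C=2C_0$.

**Coset states encode the coset relation.** Take $X=G$ and $U_x=R_x$, where $R_x|g\rangle=|gx^{-1}\rangle$. A call costs $O(1)$ reversible group operations. We have $R_xR_{x'}=R_{xx'}$ and
$$\rho_H=\frac1{|G|}\sum_{h\in H}R_h .$$
The trace of $R_g$ is $|G|$ for $g=e$ and zero otherwise. Hence
$$\operatorname{tr}(\rho_HR_x^\dagger R_{x'})=\frac1{|G|}\sum_{h\in H}\operatorname{tr}R_{hx^{-1}x'}=\begin{cases}1,&xH=x'H,\\0,&xH\ne x'H.\end{cases}$$
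Thus $\rho_H$ encodes the partition of $G$ into left cosets. Apply Theorem 2.2 with
$$k=4+\left\lceil\frac{2\log(8/\varepsilon)}{\log(T+1)}\right\rceil .$$
It simulates $\mathcal A$ on a random labeling $x\mapsto F(xH)$ with error at most $\varepsilon/2$. It uses $m=2kT$ copies and $O(kT^2)=O(m^2)$ group operations.

**Long labels.** A uniformly random function hiding $H$ corresponds to a uniformly random injection $F$.

If $2^\ell\ge|G|^2/\varepsilon$, a random $F$ fails to be injective with probability at most $\binom{|G|}2 2^{-\ell}\le\varepsilon/2$. Conditioned on being injective, it is a uniformly random injection. Replacing $F$ by a random injection therefore changes the output of $\mathcal A$ by at most $\varepsilon/2$ in trace distance.

If $2^\ell\ge CT^3/\varepsilon$, the same bound follows from Lemma 3.1. Indeed, for fixed $H$, the algorithm $\mathcal A$ followed by any measurement is a $T$-query distinguisher for $F$. In both cases the total error is at most $\varepsilon$, which proves item 1.

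**Short labels.** It remains to consider $M:=2^\ell<CT^3/\varepsilon$. There are at most $M$ cosets, so we can afford to list them. Put
$$r=\lceil M\ln(2M/\varepsilon)\rceil,\qquad \ell'=\lceil\log(2|G|^2/\varepsilon)\rceil .$$
We define an algorithm $\mathcal A'$ with access to a function $f':G\to\{0,1\}^{\ell'}$ that hides $H$. It queries $f'$ at $r$ independent uniform elements of $G$, and assigns uniformly random distinct $\ell$-bit strings to the distinct labels it sees. It then runs $\mathcal A$. Each query is answered by computing $f'$, applying this table, and uncomputing $f'$. Labels missing from the table are mapped to zero.

The sampled elements miss some coset with probability at most $Me^{-r/M}\le\varepsilon/2$. If they miss none, $\mathcal A$ receives a uniformly random $\ell$-bit function hiding $H$.

The algorithm $\mathcal A'$ makes $r+2T=\mathrm{poly}(T,1/\varepsilon)$ queries, and item 1 applies to it with error $\varepsilon/2$. Its random group elements can be obtained by measuring $r$ further copies of $\rho_H$ in the computational basis. This proves item 2, with the stated bounds on the number of operations. ∎

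## 4 Reductions from Problems on Quantum States

### 4.1 The dihedral coset problem

In the DCP with *failure parameter* $c>0$, the input is a tensor product of $\mathrm{poly}(\log N)$ registers. With probability at least $1-(\log N)^{-c}$, a register is *good*, meaning that it holds $(|0,x\rangle+|1,x+d\rangle)/\sqrt2$ for some $x$. Otherwise it holds an arbitrary basis state.

**Lemma 4.1 (Regev [Reg04, Theorem 1.1 and Definition 2.1]).** *Suppose an algorithm for the DCP with failure parameter $c$ finds $d$ in time $\mathrm{poly}(\log N)$ with probability at least $1/\mathrm{poly}(\log N)$. Then $\Theta(n^{1/2+2c})$-unique-SVP is solvable in quantum polynomial time.*

*Proof of Corollary 1.3.* The reduction from the dihedral HSP to the DCP is known [EH00, Reg04]. For the converse, write the dihedral group as $\mathbb Z_2\times\mathbb Z_N$ with product
$$(b,x)(b',x')=(b+b',\,x+(-1)^bx').$$
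The left cosets of $H_d=\{(0,0),(1,d)\}$ are the sets $\{(0,x),(1,x+d)\}$. Adding a fresh uniform element of $\mathbb Z_N$ to the second coordinate of a good register turns it into a copy of $\rho_{H_d}$. By Theorem 1.1, a polynomial-time oracle algorithm gives a polynomial-time algorithm that finds $H_d$, and hence $d$, from these copies. This proves the equivalence.

Suppose the resulting algorithm uses $m=O(\log^cN)$ copies. This always holds for some constant $c$. Under the assumptions in the last sentence of the corollary, item 1 of Theorem 1.2 with $\varepsilon=1/16$ gives it for the stated $c$, with success probability greater than $1/2$.

Run this algorithm on an instance with failure parameter $c$. All the registers it uses are good with probability at least
$$\big(1-(\log N)^{-c}\big)^m=\Omega(1).$$
It therefore finds $d$ with constant probability, and Lemma 4.1 applies. ∎

### 4.2 The state hidden subgroup problem

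In the state hidden subgroup problem [BGW25], we are given copies of a pure state $|\psi\rangle$ and can apply a unitary representation $\pi$ of $G$, controlled on the group element. We are promised that $\pi(h)|\psi\rangle=|\psi\rangle$ for $h\in H$, and that $|\langle\psi|\pi(g)|\psi\rangle|\le1-\gamma$ for $g\notin H$. The task is to find $H$.

**Corollary 4.2.** *Suppose the HSP over a family of groups is solvable in quantum polynomial time. Then the state hidden subgroup problem over that family is solvable with $\mathrm{poly}(\log|G|,1/\gamma)$ copies, controlled applications of $\pi$, and other gates.*

*Proof.* The proof of Theorem 1.1 gives a polynomial-time algorithm that finds $H$ with probability at least $8/9-1/16$ from $m=\mathrm{poly}(\log|G|)$ copies of $\rho_H$. To approximate one copy, take tensor powers as in [BGW25]: prepare
$$\frac1{\sqrt{|G|}}\sum_{g\in G}|g\rangle\otimes\big(\pi(g)|\psi\rangle\big)^{\otimes r}$$
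and keep only the first register.

The $(g,g')$ entry of the resulting density matrix is $|G|^{-1}\langle\psi|\pi(g'^{-1}g)|\psi\rangle^r$. If $gH=g'H$, it equals the corresponding entry $|G|^{-1}$ of $\rho_H$. Otherwise its modulus is at most $|G|^{-1}e^{-\gamma r}$, while the entry of $\rho_H$ is zero. The difference of the two matrices thus has Frobenius norm at most $e^{-\gamma r}$ and trace norm at most $\sqrt{|G|}\,e^{-\gamma r}$.

For $r=\lceil\gamma^{-1}\ln(16m\sqrt{|G|})\rceil$, the $m$ approximate copies are jointly within trace distance $1/16$ of $\rho_H^{\otimes m}$. The algorithm then succeeds with probability at least $8/9-1/8>2/3$. ∎
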